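\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}{Example}[section]
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\I}{\mathcal{I}}

\title[The sharp Weyl remainder]{The sharp Weyl remainder under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

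\begin{abstract}
For closed Riemannian manifolds and for convex domains in complete ones we prove Weyl's law with the optimal remainder $O(\lambda^{(n-1)/2})$. The constant depends only on the dimension and on bounds for the Ricci curvature from below, the volume and the diameter. As applications we obtain P\'olya's bound for the Neumann eigenvalues up to an error of optimal order, and the sharp Weyl law on noncollapsed Ricci limit spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete Riemannian manifold of dimension $n\geq2$ and let $\Omega\subseteq M$ be a bounded domain with piecewise smooth boundary. We assume that $\Omega$ is \emph{convex}, that is, it contains all minimizing geodesics between its points. The case where $\Omega=M$ is closed is included. Let $0=\lambda_0^N(\Omega)<\lambda_1^N(\Omega)\leq\cdots$ be the Neumann eigenvalues of the Laplacian. We write $N^N(\lambda)$ and $N^D(\lambda)$ for the numbers of Neumann and Dirichlet eigenvalues less than $\lambda$, and $\omega_n$ for the volume of the unit ball of $\R^n$.

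\begin{thm}\label{main}
For $n\geq2$, $K\geq0$ and $v>0$ there is a constant $C=C(n,K,v)$ with the following property. If for some $D>0$
\begin{equation}\label{hyp}
\diam\Omega\leq D,\qquad \Ric_M\geq-(n-1)KD^{-2},\qquad \vol\Omega\geq vD^n,
\end{equation}
then for all $\lambda>0$, and for both $N=N^N$ and $N=N^D$,
\[
\Big|N(\lambda)-\frac{\omega_n\vol\Omega}{(2\pi)^n}\,\lambda^{n/2}\Big|\leq C\big(1+D\sqrt{\lambda}\big)^{n-1}.
\]
\end{thm}

The exponent $n-1$ cannot be lowered.

\begin{ex}\label{sphere}
On the unit sphere $S^n$ the eigenvalue $j(j+n-1)$ has multiplicity of order $j^{n-1}$. Its first index is $k=\binom{n+j-1}{n}+\binom{n+j-2}{n}$, and for this $k$
\[
\lambda_k(S^n)=4\pi^2\Big(\frac{k}{\omega_n\vol S^n}\Big)^{2/n}\Big(1+\frac1j+O(j^{-2})\Big).
\]
Here $1/j$ is of order $k^{-1/n}$.
\end{ex}

For a fixed smooth manifold the remainder $O(\lambda^{(n-1)/2})$ is due to Levitan, Avakumovi\'c and H\"ormander \cite{Le,Av,Ho}, and to Seeley \cite{Se} when there is a boundary. Their constants involve derivatives of the metric. Zielinski \cite{Zi} and Bronstein and Ivrii \cite{BI} reduced the required smoothness to slightly more than $C^1$. Under \eqref{hyp} not even the $C^0$ harmonic radius is controlled. In this generality Ambrosio, Honda and Tewodrose \cite{AHT} and Zhang and Zhu \cite{ZZ} proved the leading term of Weyl's law on the limit spaces. We know of no earlier bound of the optimal order for the remainder.

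Our starting point is Funano's note \cite{F}, which proves for $\Ric\geq0$ that P\'olya's conjectured bound for $\lambda_k^N(\Omega)$ holds up to a universal factor. Theorem \ref{main} gives the factor $1+O(k^{-1/n})$ when the volume is bounded below. By Example \ref{sphere} this order is the best possible. See Section \ref{polya}.

The proof does not use the wave equation. We cut $\Omega$, along a set of bounded area, into pieces carrying harmonic coordinates in which the metric has bounded variation on the scale of the wavelength. The eigenvalue count is then compared with that of a matrix on $\Z^n$, which we study after adding an absorbing term proportional to the variation of the metric.

\section{Preliminaries}

From now on $C$ and $c$ denote positive constants depending only on $n,K,v$, unless something else is said. In this section we assume \eqref{hyp} with $D=1$. By the Bishop--Gromov inequality, balls of radius $t\leq10$ centered within distance $10$ of $\Omega$ have volume between $ct^n$ and $Ct^n$, and their boundaries have area at most $Ct^{n-1}$. They also satisfy Buser's Poincar\'e inequality \cite{B2}, with constant $Ct^2$.

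\begin{lem}\label{convex}
Let $x\in\Omega$ and $0<t\leq1$.
\begin{enumerate}
\item $\vol(B_t(x)\cap\Omega)\geq ct^n$.
\item If $f\in H^1(\Omega)$ has mean zero on $B_t(x)\cap\Omega$, then
\[
\int_{B_t(x)\cap\Omega}|f|^2\leq Ct^2\int_{B_{3t}(x)\cap\Omega}|\nabla f|^2.
\]
\item $\vol\{y\in\Omega\mid d(y,\partial\Omega)<t\}\leq Ct$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\Omega$ is convex, (1) is the Bishop--Gromov inequality in $\Omega$, and (2) follows from the segment inequality \cite[Theorem 2.11]{CC}.

For (3), let $y$ be a smooth point of $\partial\Omega$ with inner normal $\nu$. For an inward unit vector $e$ let $\tau(y,e)$ be the minimum of $1$ and the time at which the geodesic with velocity $e$ first leaves $\overline\Omega$. Almost every point of $\Omega$ is joined to $y$ by a unique minimizing geodesic, and this geodesic lies in $\overline\Omega$. Hence $v\leq C\int\tau\,de$ by Bishop's inequality. As $\tau\leq1$, it follows that $\int\tau\langle e,\nu\rangle\,de\geq c$. By Santal\'o's formula the integral of the left side over $\partial\Omega$ is at most $n\omega_n\vol\Omega$. So $\partial\Omega$ has area at most $C$. Its smooth part has nonnegative second fundamental form, and almost every point of $\Omega$ has a nearest boundary point in the smooth part. The Heintze--Karcher inequality now gives (3).
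\end{proof}

Call a ball $B_t(x)\subseteq M$ \emph{$\delta$-flat} if $\Ric_M\geq-\delta t^{-2}$ and the pointed Gromov--Hausdorff distance from $B_{t/\delta}(x)$ to the Euclidean ball of the same radius is at most $\delta t$. A harmonic map $u\colon B_t(x)\to\R^n$ is an \emph{$\varepsilon$-splitting} if, with $G=(\langle\nabla u^i,\nabla u^j\rangle)_{ij}$,
\[
\sup_{B_t(x)}|\nabla u|\leq1+\varepsilon,\qquad \fint_{B_t(x)}|G-I|\leq\varepsilon,\qquad t^2\fint_{B_t(x)}|\nabla^2u|^2\leq\varepsilon^2 .
\]
The first part of the next proposition is due to Cheeger and Colding \cite{CC}; see \cite[Section 4]{CJN} for this formulation. The second part is contained in the canonical Reifenberg theorem of Cheeger, Jiang and Naber.

\begin{prop}[{\cite{CC}, \cite[Theorem 7.10]{CJN}}]\label{split}
\leavevmode
\begin{enumerate}
\item For each $\varepsilon>0$ there is $\delta(n,\varepsilon)>0$ such that every $\delta$-flat ball with $\delta\leq\delta(n,\varepsilon)$ carries an $\varepsilon$-splitting.
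\item There is $\varepsilon_0(n)>0$ such that, if $\delta,\varepsilon\leq\varepsilon_0$, any $\varepsilon$-splitting $u$ of a $\delta$-flat ball $B_{2t}(x)$ is a diffeomorphism of $B_t(x)$ onto its image, and $|u(y)-u(x)|\geq t/2$ when $d(x,y)=t$. In particular $u(B_t(x))\supseteq B_{t/2}(u(x))$.
\end{enumerate}
\end{prop}

Let $r_\delta(x)$ be the supremum of those $r\leq1$ for which $B_t(y)$ is $\delta$-flat whenever $t+d(x,y)\leq r$. This function is positive and $1$-Lipschitz.

\begin{prop}[{\cite{CN,CC1}}]\label{strat}
For $p\in\Omega$ and $0<t\leq1$,
\[
\vol\{x\in B_2(p)\mid r_\delta(x)<t\}\leq C(n,K,v,\delta)\,t^{3/2}.
\]
In particular $\int_{B_2(p)}r_\delta^{-1}\leq C(n,K,v,\delta)$.
\end{prop}

This is the quantitative stratification of Cheeger and Naber \cite[Theorem 1.3]{CN} for the stratum of dimension $n-2$. It is combined with two facts from \cite{CC1}: a noncollapsed limit cone which splits off $\R^{n-1}$ is $\R^n$, and in an almost Euclidean ball all smaller interior balls are almost Euclidean.

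\section{Proof of Theorem \ref{main}}

The heart of the proof is a Weyl law for matrices on $\Z^n$ whose symbols have bounded variation. Let $\Theta$ be the set of real symmetric $n\times n$ matrices with $\|\theta-I\|\leq1/2$. Give $\T^n=(\R/2\pi\Z)^n$ its Haar probability measure $d\xi$. A \emph{symbol} is a smooth function on $\Theta\times\T^n$. A real symbol $a$ is \emph{nondegenerate} if $\T^n$ is covered by finitely many open sets $O$, called \emph{patches}, each of one of two types:
\begin{itemize}
\item[(E)] $|a|$ is bounded away from $0$ on $\Theta\times O$;
\item[(P)] for some $e\in\R^n$, the derivative $\partial_ea=e\cdot\nabla_\xi a$ has a positive lower bound on $\Theta\times O$.
\end{itemize}

Let $\Lambda\subset\Z^n$ be finite, and let $\partial\Lambda$ be the set of its points having a neighbor outside $\Lambda$. Suppose that $\theta_x\in\Theta$ and $\gamma_x>0$ are given for $x\in\Lambda$. With $\langle x\r\rangle$ denoting $(1+|x|^2)^{1/2}$, assume that for some $A$
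\begin{equation}\label{weight}
\begin{gathered}
\gamma_x\leq A,\qquad \gamma_x\leq A\langle x-y\rangle^{n+1}\gamma_y,\\
|\theta_x-\theta_y|\leq A\gamma_x\ \text{ if }|x-y|=1,\qquad \gamma_x\geq1/A\ \text{ on }\partial\Lambda .
\end{gathered}
\end{equation}
Put $\Gamma=\sum_x\gamma_x$ and $\|f\|_\gamma^2=\sum_x\gamma_x|f_x|^2$. We also regard $\gamma$ as a diagonal matrix. For a symbol $b$ and $x,y\in\Lambda$ set
\[
\Op(b)_{xy}=\int e^{i(x-y)\cdot\xi}\,b(\theta_x,\xi)\,d\xi,\qquad \I(b)=\sum_{x\in\Lambda}\int b(\theta_x,\xi)\,d\xi .
\]
For a matrix $E$, the notation $E=O(\gamma)$ means that $\sum_y(|E_{xy}|+|E_{yx}|)\leq C\gamma_x$ for all $x$. Let $n_-(T)$ be the number of negative eigenvalues of $T$.

\begin{lem}\label{key}
If $a$ is nondegenerate and $T=\Op(a)+O(\gamma)$ is Hermitian, then
\[
|n_-(T)-\I(1_{\{a<0\}})|\leq C\Gamma .
\]
The constant depends only on $n$, $a$, $A$ and the constant in $O(\gamma)$.
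\end{lem}

Until the end of the proof of this lemma, constants may depend on these data and on fixed auxiliary symbols. They never depend on $\Lambda$, $(\theta_x)$ or $\gamma$.

We need a simple calculus. If $E=O(\gamma)$, then Schur's test gives
\[
|\langle Ef,f'\rangle|\leq C\|f\|_\gamma\|f'\|_\gamma,\qquad \|Ef\|\leq C\|f\|_\gamma,\qquad \sum_{x,y}|E_{xy}|\leq C\Gamma .
\]
The entries of $\Op(b)$ decrease rapidly away from the diagonal. Hence, by \eqref{weight}, $\Op(b)$ is bounded for $\|\cdot\|$ and for $\|\cdot\|_\gamma$, and its products with $E$ are $O(\gamma)$. Following a shortest lattice path from $x\in\Lambda$ to $y$ we find
\begin{equation}\label{path}
|\theta_x-\theta_y|\leq C\gamma_x\langle x-y\rangle^{n+2}\ \ (y\in\Lambda),\qquad 1\leq C\gamma_x\langle x-y\rangle^{n+1}\ \ (y\notin\Lambda).
\end{equation}
So, in the sum which defines a product, freezing $\theta$ at $x$ and extending the summation to $\Z^n$ yields
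\begin{equation}\label{calc}
\Op(b)\Op(b')=\Op(bb')+O(\gamma),\qquad \Op(b)^*=\Op(\bar b)+O(\gamma).
\end{equation}
The first constant is at most $C\|b\|_{C^{k_0}}\|b'\|_{C^{k_0}}$, where $k_0$ depends only on $n$. Writing $b-c/2$ as a square we get
\begin{equation}\label{garding}
b\geq c\quad\Longrightarrow\quad \Re\Op(b)\geq c/2-C\gamma .
\end{equation}
For $X_e=\diag(e\cdot x)$ we have the exact identity
\begin{equation}\label{comm}
[X_e,\Op(b)]=\Op(i\partial_eb).
\end{equation}
Finally, let $T=\Op(q)+O(\gamma)$ be invertible, where $q$ has no zeros. Apply \eqref{calc} to $T\Op(r/q)$ and use $\Tr\Op(b)=\I(b)$. This gives
\begin{equation}\label{param}
\big|\Tr\big(T^{-1}\Op(r)\big)-\I(r/q)\big|\leq C\,\|r/q\|_{C^{k_0}}\max_{x,y}|(T^{-1})_{xy}|\;\Gamma .
\end{equation}

A \emph{damping} is a finite sum $\beta=\sum_jb_j^2$ of squares of smooth real functions of $\xi$ alone. We consider symbols $p=a+i\beta$, acting on $\ell^2(\Lambda)$. We also allow pairs $p=\diag(a+i\beta,a+i\beta')$, acting on $\ell^2(\Lambda)\oplus\ell^2(\Lambda)$. The next lemma is a positive commutator estimate in the spirit of Mourre \cite{Mo}. Its point is that the absorption $\gamma$ pays for all errors of the calculus.

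\begin{lem}\label{resolvent}
If $T=\Op(p)+O(\gamma)$ and $\Im T\geq\gamma$, then all entries of $T^{-1}$ are bounded by $C$.
\end{lem}

\begin{proof}
We treat a single symbol. For a pair the argument applies to each component, because the off-diagonal blocks are $O(\gamma)$.

Let $Tf=\delta_x$ and $m=1+\|f\|_\infty$. Put $S=\Re\Op(a)$ and $R_j=\Op(b_j)$, so that $T=S+i\sum R_j^*R_j+O(\gamma)$. Since $\langle(\Im T)f,f\rangle\leq m$, we obtain in turn
\[
\|f\|_\gamma^2\leq m,\qquad \|R_jf\|^2\leq Cm,\qquad \|Sf\|^2\leq Cm .
\]
Let $\chi(\xi)$ belong to a partition of unity subordinate to the patches, and let $g=\Op(\chi)f$. It is enough to prove $\|g\|_\infty^2\leq Cm$, for summing over the partition then gives $\|f\|_\infty^2\leq Cm$. On a patch of type (E) this follows from $\Op(\chi)=\Op(\chi/a)S+O(\gamma)$.

Now let the patch $O$ be of type (P), with direction $e$. By \eqref{calc},
\begin{equation}\label{Sg}
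Sg=\Op(\chi)\delta_x-i\sum R_j^*R_jg+O(\gamma)f,\qquad \|g\|_\gamma^2+\|R_jg\|^2\leq Cm .
\end{equation}
Fix $y\in\Lambda$ and a large $L$. Define diagonal matrices by
\[
\mu_z=\arctan(t_z/L),\qquad \nu_z=\sqrt L\,/\,|L+it_z|,\qquad t_z=e\cdot(z-y).
\]
As functions of $t$ they satisfy $\mu'=\nu^2$ and $|\nu(t')/\nu(t)-1|\leq|t-t'|/L$. Hence, if $B$ is $\Op(b)$ or its adjoint,
\[
[\mu,B]=\nu\big([X_e,B]+B_1\big)\nu,\qquad [\nu,B]=B_2\nu,\qquad \|B_1\|+\|B_2\|\leq C/L .
\]
Take the inner product of \eqref{Sg} with $\mu g$. The first and the last term on the right contribute at most $Cm$. The middle terms contribute at most $C\sum\|R_jg\|(\|R_jg\|+\|\nu g\|)$. Taking imaginary parts and using \eqref{comm} we get
\begin{equation}\label{mourre}
\Re\langle\Op(\partial_ea)\nu g,\nu g\rangle\leq Cm+C\sqrt m\,\|\nu g\|+CL^{-1}\|\nu g\|^2 .
\end{equation}
Choose $\tilde\chi\in C_c^\infty(O)$ equal to $1$ on the support of $\chi$, and put $Y=\Op(1-\tilde\chi)$. Then $\partial_ea+C(1-\tilde\chi)^2\geq c$ everywhere. Also $Yg=O(\gamma)f$, whence $\|Y\nu g\|\leq C\sqrt m+CL^{-1}\|\nu g\|$. By \eqref{garding}, the left side of \eqref{mourre} is therefore at least $(c-C/L)\|\nu g\|^2-Cm$. For a fixed large $L$ it follows that $\|\nu g\|^2\leq Cm$. Thus $|g_y|^2\leq L\|\nu g\|^2\leq Cm$.
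\end{proof}

If $T$ is invertible and $\Im T\geq0$, let $\Phi(T)$ be $1/\pi$ times the sum of the arguments of its eigenvalues, taken in $[0,\pi]$. This is a continuous branch of $\pi^{-1}\arg\det T$, and it equals $n_-(T)$ when $T$ is Hermitian. Since the complex general linear group is connected,
\begin{equation}\label{congr}
\Phi(B^*TB)=\Phi(T)\qquad\text{for invertible }B .
\end{equation}
We say that $T$ \emph{represents} $p$ if $T$ is invertible, $\Im T\geq0$ and $T=\Op(p)+O(\gamma)$. By \eqref{calc}, the matrix $\Op(p)+iC\gamma$ represents $p$ when $C$ is large.

\begin{lem}\label{stable}
If $T$ and $T'$ represent $p$, then $|\Phi(T)-\Phi(T')|\leq C\Gamma$.
\end{lem}

\begin{proof}
Along the segment from $T+i\gamma$ to $T'+i\gamma$, the derivative of $\log\det$ is bounded by $C\sum|T_{xy}-T'_{xy}|\leq C\Gamma$, by Lemma \ref{resolvent}. It remains to compare $T$ with $T+i\gamma$.

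The eigenvalues $z_j$ of $i\gamma^{1/2}T^{-1}\gamma^{1/2}$ have $\Re z_j\geq0$, and $\det(T+it\gamma)=\det T\prod(1+tz_j)$. Thus
\[
\pi\big(\Phi(T+i\gamma)-\Phi(T)\big)=\sum\arg(1+z_j),\qquad |\arg(1+z_j)|<\pi/2 .
\]
The numbers $w_j=z_j/(1+z_j)$ satisfy $|w_j|^2\leq\Re w_j$ and $|\arg(1+z_j)-\Im w_j|\leq C|w_j|^2$. So the last sum is at most $C|\sum w_j|$ in absolute value. But $\sum w_j=i\Tr(\gamma(T+i\gamma)^{-1})$, which is $O(\Gamma)$ by Lemma \ref{resolvent}.
\end{proof}

Call a damping $\beta$ \emph{good} if
\[
\Phi(T)=\pi^{-1}\I(\arg(a+i\beta))+O(\Gamma)
\]
for one, and hence for every, matrix $T$ representing $a+i\beta$. Here the argument lies in $[0,\pi]$, and the zeros of $a(\theta,\cdot)$ form a null set. We want to show that $0$ is good.

If all undamped waves travel in one direction, then conjugation by an exponential weight absorbs them and leaves the determinant unchanged. The next proof is an approximate form of this device of Combes and Thomas \cite{CT}.

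\begin{lem}\label{onepatch}
If the zero set of $\beta$ is contained in one patch $O$, then $\beta$ is good.
\end{lem}

\begin{proof}
First suppose that $T=\Op(q)+O(\gamma)$, where $\Im T\geq c$ and $\Im q\geq c$. Differentiate $\log\det((1-t)T+it)$ for $0\leq t\leq1$ and apply \eqref{param}. We find
\begin{equation}\label{elliptic}
\Phi(T)=\pi^{-1}\I(\arg q)+O(\Gamma).
\end{equation}

Let $p=a+i\beta$ and $T_0=\Op(p)+iC_1\gamma$, with $C_1$ large. Note that $\beta\geq c$ outside $O$. If $O$ is of type (E), then $|p+it|\geq c$ for $0\leq t\leq1$. By \eqref{param} and Lemma \ref{resolvent}, applied with the dampings $\beta+t$, the derivative of $\log\det(T_0+it)-\I(\log(p+it))$ is $O(\Gamma)$. At $t=1$ we can use \eqref{elliptic}.

If $O$ is of type (P), put $l=k_0+2$ and
\[
p_t=\sum_{j=0}^{l}\frac{(it\partial_e)^jp}{j!},\qquad T_t=\Op(p_t)+iC_1\gamma,\qquad r=\frac{(i\partial_e)^{l+1}p}{l!}.
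\]
Choose $B$ so that $\partial_ea+B\beta\geq c$ everywhere. We have
\[
\Im p_t=(1-Bt)\beta+t(\partial_ea+B\beta)+O(t^2).
\]
Since $\Re\Op(\beta)\geq-C\gamma$, it follows from \eqref{garding} that $\Im p_t\geq ct$ and $\Im T_t\geq ct$ for $0\leq t\leq t_0$, provided $t_0$ is small and $C_1$ is large. Hence $\|T_t^{-1}\|\leq C/t$ and $\|r/p_t\|_{C^{k_0}}\leq Ct^{-k_0-1}$. By \eqref{comm},
\[
\frac{dp_t}{dt}=i\partial_ep_t-t^lr,\qquad \frac{dT_t}{dt}=[X_e,T_t]-t^l\Op(r).
\]
Now $\Tr(T_t^{-1}[X_e,T_t])=0$. Also $\I(\partial_ep_t/p_t)=0$, because $\log p_t$ is single valued. Therefore \eqref{param} gives
\[
\Big|\frac d{dt}\big(\log\det T_t-\I(\log p_t)\big)\Big|\leq C\,t^{\,l-k_0-2}\,\Gamma=C\Gamma .
\]
We integrate the imaginary part over $(0,t_0)$ and use \eqref{elliptic} at $t=t_0$. As $t\to0$, the function $\arg p_t$ converges boundedly and almost everywhere to $\arg p$.
\end{proof}

Different directions are put together by the rotation trick familiar from Whitehead's lemma in $K$-theory.

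\begin{lem}\label{glue}
Let $\beta,\beta_1,\beta_2$ be dampings, where $\beta_1$ and $\beta_2$ have disjoint supports. If $\beta+\beta_1$, $\beta+\beta_2$ and $\beta+\beta_1+\beta_2$ are good, then so is $\beta$.
\end{lem}

\begin{proof}
Put $p=a+i\beta$. Let $U(\xi)$ be the plane rotation through a smooth angle which is $\pi/2$ on the support of $\beta_1$ and $0$ on the support of $\beta_2$. Then
\[
U^*\diag(p,\ p+i\beta_1+i\beta_2)\,U=\diag(p+i\beta_1,\ p+i\beta_2),
\]
since outside the two supports both sides are scalar. Choose $0<\varepsilon\leq\min\gamma_x$ such that $B=\Op(U)+\varepsilon I$ is invertible. If $T$ represents $p$ and $T'$ represents $p+i\beta_1+i\beta_2$, then $B^*(T\oplus T')B$ represents the pair on the right, by \eqref{calc}. By \eqref{congr} and Lemma \ref{stable},
\[
\Phi(T)+\Phi(T')=\Phi(T_1)+\Phi(T_2)+O(\Gamma),
\]
where $T_j$ represents $p+i\beta_j$. The arguments of the four symbols satisfy the same relation pointwise, with no error.
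\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Let $O_1,\dots,O_m$ be the patches. We show by induction on $j$ that $\beta$ is good if its zero set $Z$ lies in $O_1\cup\dots\cup O_j$. The case $j=1$ is Lemma \ref{onepatch}.

For $j>1$ the compact sets $Z\setminus O_j$ and $Z\setminus(O_1\cup\dots\cup O_{j-1})$ are disjoint. Take dampings $\beta_1,\beta_2$ with disjoint supports which are positive on the first and the second set respectively. The zeros of $\beta+\beta_1$ and of $\beta+\beta_1+\beta_2$ lie in $O_j$, and those of $\beta+\beta_2$ lie in $O_1\cup\dots\cup O_{j-1}$. So Lemma \ref{glue} applies.

In particular $\beta=0$ is good. Only finitely many dampings are used to see this, and they depend only on the patches. Finally, for small $\varepsilon>0$ the matrix $T+\varepsilon I$ represents $a$, and $\Phi(T+\varepsilon I)=n_-(T)$.
\end{proof}

We return to the manifold. Assume \eqref{hyp} with $D=1$, and then multiply all distances by a number $s\geq s_0(n,K,v)$. The rest of this section refers to the rescaled metric. The following lemma provides the coordinates. Its stopping rule is a weighted maximal function argument of a kind used, for instance, in \cite{BNS}.

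\begin{lem}\label{chart}
There are a finite set $\Lambda\subset\Z^n$, matrices $\theta_x\in\Theta$ for $x\in\Lambda$, an open set $U\subseteq\Omega$ and a harmonic diffeomorphism $u\colon U\to\Lambda+(-2,2)^n$ with the properties below. Here $G=(\langle\nabla u^i,\nabla u^j\rangle)_{ij}$,
\[
Q_x=u^{-1}\big(x+[-\tfrac12,\tfrac12)^n\big),\qquad Q_x^*=u^{-1}\big(x+(-2,2)^n\big),
\]
and $\eta_x=\|G-\theta_x\|_{L^2(Q_x^*)}$.
\begin{enumerate}
\item $|G|\leq C$, and each $Q_x^*$ lies in a ball $B_x\subseteq\Omega$ of radius $R=20n$.
\item $\sum_x\eta_x+\#\partial\Lambda\leq Cs^{n-1}$.
\item $\Omega\setminus\bigcup_xQ_x$ is covered by at most $Cs^{n-1}$ unit balls whose centers form a $1$-separated subset of $\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
We choose a small $\varepsilon=\varepsilon(n,K,v)$ below, and then $\delta$ according to Proposition \ref{split}. Let $r$ be the rescaled function $r_\delta$, and put $\varrho=\max(r/8,1)$. By Vitali's lemma we can cover $\overline\Omega$ by finitely many balls $B_{\varrho(x_i)}(x_i)$, with $x_i\in\Omega$, such that the concentric balls of one fifth the radius are disjoint. We call them roots. Since $\varrho$ is Lipschitz, Proposition \ref{strat} gives
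\[
\sum_i\varrho(x_i)^{n-1}\leq C\int_{B_{2s}(x_1)}\varrho^{-1}\leq Cs^{n-1}.
\]

Starting from the roots we construct a family of balls. A ball of radius less than $10R$ is called terminal and has no children. Every other ball $B=B_t(x)$ of the family will satisfy $r(x)\geq8t$. Choose for it an $\varepsilon$-splitting $u_B$ of $B_{4t}(x)$. Call $y\in B$ bad if
\[
\int_{B_\tau(y)}|\nabla^2u_B|^2>\varepsilon\,\tau^{n-1}/t\qquad\text{for some }\tau\in[1,t].
\]
The integral of $|\nabla^2u_B|^2$ over $B_{4t}(x)$ is at most $C\varepsilon^2t^{n-2}$. By Vitali's lemma the bad points are therefore covered by finitely many balls $B_{t_i}(y_i)$, with $y_i\in B$ and $t_i\geq1$, such that
\[
\sum_it_i^{n-1}\leq C\varepsilon t^{n-1}\leq2^{-n}t^{n-1}.
\]
These are the children of $B$. They satisfy $t_i\leq t/2$ and $r(y_i)\geq7t\geq8t_i$. The construction thus stops after finitely many generations, and the sum of $t^{n-1}$ over the whole family is at most $Cs^{n-1}$.

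If $y\in B$ is not bad, the Poincar\'e inequality bounds the mean oscillation of the Gram matrix $G$ of $u_B$ on $B_\tau(y)$ by $C(\varepsilon\tau/t)^{1/2}$. Summing over dyadic radii gives
\begin{equation}\label{telescope}
\fint_{B_\tau(y)}|G-I|\leq C\sqrt\varepsilon\qquad(1\leq\tau\leq t).
\end{equation}
So $u_B$ is a $C\sqrt\varepsilon$-splitting of $B_{2R}(y)$. For small $\varepsilon$ we may use Proposition \ref{split} (2) on $B_{4t}(x)$ and on $B_{2R}(y)$. It shows that $u_B$ is a diffeomorphism on $B_{2t}(x)$ and that
\begin{equation}\label{onto}
u_B(B_R(y))\supseteq B_{R/2}(u_B(y)).
\end{equation}

Let $Z$ be the union of $\partial\Omega$, the boundaries of all balls of the family, and the terminal balls. By Lemma \ref{convex} (3) and the bound for areas of spheres, the set
\[
Z'=\{y\in\Omega\mid d(y,Z)\leq13R\}
\]
has volume at most $Cs^{n-1}$. List the nonterminal balls as $B_1,B_2,\dots$, and write $u_j=u_{B_j}$. Let $P_j$ be $B_j$ with its children removed, and let $\Omega_j=(\Omega\cap P_j)\setminus\bigcup_{i<j}P_i$. The sets $\Omega_j$ are disjoint and cover $\Omega\setminus Z$. If $y\in\Omega_j$, then $B_{d(y,Z)}(y)\subseteq\Omega_j$.

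Let $\Lambda_j$ consist of the $x\in\Z^n$ for which $x+[-\frac12,\frac12)^n$ contains $u_j(y)$ for some $y\in\Omega_j$ with $d(y,Z)\geq10R$. For each such $x$ fix one such $y$, put $B_x=B_R(y)$, and let $\theta_x$ be the mean of $G$ on $B_x$. Then $\theta_x\in\Theta$ by \eqref{telescope}, and $Q_x^*\subseteq B_x\subseteq\Omega_j$ by \eqref{onto}. Translate the maps $u_j$ by integer vectors so that the sets $\Lambda_j+(-2,2)^n$ are disjoint. Together they define $\Lambda$, $U$ and $u$, and (1) holds.

Since $1=\int_{Q_x}\sqrt{\det G}$, we have $\vol Q_x\geq c$. As the $Q_x$ are disjoint, the balls $B_x$ have bounded overlap, and $\#\Lambda_j\leq Ct^n$ if $B_j$ has radius $t$. The Poincar\'e inequality gives $\eta_x^2\leq C\int_{B_x}|\nabla^2u|^2$. Hence
\[
\sum_{x\in\Lambda_j}\eta_x\leq C\,(t^n)^{1/2}(t^{n-2})^{1/2}=Ct^{n-1}.
\]
If $x\in\partial\Lambda$, then $B_x$ contains a point at distance less than $10R$ from $Z$, and so $Q_x\subseteq Z'$. This proves (2). Finally, $\Omega\setminus\bigcup Q_x$ lies within distance $10R$ of $Z$. A maximal $1$-separated subset of it satisfies (3), by Lemma \ref{convex} (1).
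\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may take $D=1$. Let $\lambda_*=\lambda_*(n,K,v)\leq1/64$ be chosen below, and rescale by $s=\sqrt{\lambda/\lambda_*}$. By the monotonicity of $N$ we may assume $s\geq s_0$. Put $W=(2\pi)^{-n}\omega_n\lambda_*^{n/2}\vol\Omega$. Since $N^D\leq N^N$, we have to prove
\begin{equation}\label{goal}
N^D(\lambda_*)\geq W-Cs^{n-1},\qquad N^N(\lambda_*)\leq W+Cs^{n-1}.
\end{equation}

Take the data of Lemma \ref{chart} and set
\[
\gamma_x=\sum_{y\in\Lambda}\langle x-y\rangle^{-n-1}\big(\eta_y+1_{\partial\Lambda}(y)\big).
\]
For neighbors $x,y\in\Lambda$ we have $Q_x\subseteq Q_y^*$, so that $|\theta_x-\theta_y|\leq C(\eta_x+\eta_y)$. Thus \eqref{weight} holds with $A\leq C$, and $\Gamma\leq Cs^{n-1}$.

Put $\rho(\theta)=(\det\theta)^{-1/2}$ and $\rho_x=\rho(\theta_x)$. We also write $\rho$ for the diagonal matrix $(\rho_x)$. In the coordinates $z=u$ we have $dz=\sqrt{\det G}\,d\vol$. Because $G$ is bounded,
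\begin{equation}\label{measure}
\int_{Q_x^*}\big|1-\rho_x\sqrt{\det G}\big|\,d\vol\leq C\eta_x .
\end{equation}
Let $\ell(\theta,\xi)=\theta\xi\cdot\xi-\lambda_*$ for $\xi\in(-\pi,\pi)^n$. It is positive for $|\xi|\geq1/4$. By \eqref{measure} and Lemma \ref{chart},
\begin{equation}\label{weyl}
\I(1_{\{\ell<0\}})=(2\pi)^{-n}\omega_n\lambda_*^{n/2}\sum_x\rho_x=W+O(s^{n-1}).
\end{equation}

Fix smooth even functions $\sigma,\chi$ of $\xi$ with values in $[0,1]$. We require that $\sigma$ has compact support in $(-\pi,\pi)^n$ and equals $1$ for $|\xi|\leq1$, and that $\chi$ is supported in $|\xi|\leq1$ and equals $1$ for $|\xi|\leq1/2$. For $b$ with compact support in $(-\pi,\pi)^n$ let $\check b(z)=\int e^{iz\cdot\xi}b\,d\xi$ for $z\in\R^n$. Choose $\psi\in C_c^\infty(\Lambda+(-2,2)^n)$ equal to $1$ on $\Lambda+[-1,1]^n$, with derivatives bounded in terms of $n$. Define $J\colon\ell^2(\Lambda)\to C_c^\infty(\Omega)$ and $J_0\colon\ell^2(\Lambda)\to L^2(\Omega)$ by
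\[
J\alpha=\sum_x\alpha_x\,\psi(u)\,\check\sigma(u-x),\qquad J_0\alpha=\sum_x\alpha_x1_{Q_x}.
\]
Both have norm at most $C$ as maps to $L^2(\Omega)$. Let $H=-\Delta-\lambda_*$. We claim that
\begin{gather}
J^*J=\Op(\rho\sigma^2)+O(\gamma),\qquad J^*HJ=\Op(\rho\ell\sigma^2)+O(\gamma),\label{gram}\\
\rho^{-1}J^*J_0=\Op(\kappa)+O(\gamma),\qquad \kappa=\sigma\prod_i\frac{\sin(\xi_i/2)}{\xi_i/2},\label{cell}\\
HJ\Op(\chi)=J\Op(\ell\chi)+\mathcal R,\qquad \|\mathcal R\alpha\|\leq C\|\alpha\|_\gamma,\quad J^*\mathcal R=O(\gamma).\label{inter}
\end{gather}

To see this, note that $\Delta(\varphi\circ u)=\sum G^{ij}(\partial_i\partial_j\varphi)\circ u$, because $u$ is harmonic. Consider the row or column with index $x$. Replace $G$ and all $\theta_y$ by $\theta_x$, the measure $d\vol$ by $\rho_x\,dz$, the function $\psi$ by $1$, and $\Lambda$ by $\Z^n$. The formulas then hold with no error, by Plancherel's theorem and the identity
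\[
\sum_{y\in\Z^n}\check b(y-x)\,\check\sigma(z-y)=(b\sigma)^\vee(z-x).
\]
By \eqref{path} and \eqref{measure}, the replacements made at a site $y$ or on a cell $Q_y^*$ cost at most $C\gamma_x\langle x-y\rangle^{n+2}$, and this is multiplied by rapidly decreasing factors. Here we use that $\psi(z)\neq1$ only if the lattice point nearest to $z$ is not in $\Lambda$. So the error matrices have entries bounded by $C_m\gamma_x\langle x-y\rangle^{-m}$ for every $m$, and $\|\mathcal R\delta_x\|_{L^2(Q_y^*)}$ has the same bound. This proves the claim, with constants independent of $\lambda_*$.

Write $q(f)=\int_\Omega(|\nabla f|^2-\lambda_*|f|^2)$. For $c_1>0$ consider the symbols
\[
a_+=\rho\ell\sigma^2+(1-\chi)^2,\qquad a_-=\rho\ell(2\chi-\chi^2)+c_1(1-\chi)^2 .
\]
They equal $\rho\ell$ for $|\xi|\leq1/2$ and are positive for $|\xi|\geq1/4$. Near a point $\xi_0$ with $0<|\xi_0|<1/2$ they satisfy (P) with $e=\xi_0$. Near every other point they satisfy (E). So they are nondegenerate, and $\{a_\pm<0\}=\{\ell<0\}$.

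By \eqref{gram}, the Hermitian matrix $T_+=J^*HJ+\Op(1-\chi)^*\Op(1-\chi)$ equals $\Op(a_+)+O(\gamma)$. Since $q(J\alpha)\leq\langle T_+\alpha,\alpha\rangle$, we have $N^D(\lambda_*)\geq n_-(T_+)$. Lemma \ref{key} and \eqref{weyl} give the first half of \eqref{goal}.

For the second half let $f\in H^1(\Omega)$, and put
\[
\alpha=\rho^{-1}J^*f,\qquad f_0=J\Op(\chi)\alpha,\qquad h=f-f_0 .
\]
We have $q(f)=q(h)+2\Re\langle f,Hf_0\rangle-q(f_0)$. Insert \eqref{inter} in the middle term and write $\langle f,\mathcal R\alpha\rangle=\langle h,\mathcal R\alpha\rangle+\langle f_0,\mathcal R\alpha\rangle$. Using \eqref{gram} for the last term, we get
\begin{equation}\label{split-energy}
q(f)\geq q(h)-C\|h\|\,\|\alpha\|_\gamma+\Re\big\langle\Op\big(\rho\ell(2\chi-\chi^2)\big)\alpha,\alpha\big\rangle-C\|\alpha\|_\gamma^2 .
\end{equation}
Also, by \eqref{gram},
\begin{equation}\label{Jh}
\rho^{-1}J^*h=\Op(1-\chi)\alpha+O(\gamma)\alpha .
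\end{equation}

Thus $h$ has essentially no low frequencies, and we can deduce a Poincar\'e inequality for it. Let $\bar h_x$ be the mean of $h$ on $Q_x$, and let $\varepsilon_1<1/A$ be a small constant. We impose two sets of conditions on $f$:
\begin{itemize}
\item $\bar h_x=0$ whenever $\gamma_x>\varepsilon_1$, in particular on $\partial\Lambda$;
\item $h$ has mean zero on $B\cap\Omega$ for each ball $B$ in Lemma \ref{chart} (3).
\end{itemize}
These are at most $Cs^{n-1}$ linear conditions. Extend $\bar h$ by zero to $\Z^n$. The Poincar\'e inequality on the balls $B_x$ and Lemma \ref{convex} (2) give
\begin{equation}\label{poinc}
\|h-J_0\bar h\|^2+\sum_{|x-y|=1}|\bar h_x-\bar h_y|^2\leq C\|\nabla h\|^2 .
\end{equation}
Let $\chi_0$ be smooth and supported in $|\xi|\leq1/2$, with $\chi_0(0)=1$. Apply $\Op(\chi_0)$ to \eqref{Jh}. Since $\chi_0(1-\chi)=0$, it follows from \eqref{cell} and \eqref{poinc} that
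\[
\|\Op(\chi_0\kappa)\bar h\|\leq C\big(\|\nabla h\|+\|\alpha\|_\gamma+\|\bar h\|_\gamma\big).
\]
As $|1-\chi_0\kappa|\leq C|\xi|$, we also have $\|\bar h-\Op(\chi_0\kappa)\bar h\|\leq C\|\nabla h\|$ by \eqref{poinc}. Moreover $\|\bar h\|_\gamma^2\leq\varepsilon_1\|\bar h\|^2$. For small $\varepsilon_1$ we conclude that
\[
\|h\|^2\leq C_0\big(\|\nabla h\|^2+\|\alpha\|_\gamma^2\big),
\]
where $C_0$ does not depend on $\lambda_*$.

Now choose $\lambda_*\leq1/(4C_0)$. Then, by \eqref{Jh},
\[
q(h)-C\|h\|\,\|\alpha\|_\gamma\geq\frac{\|h\|^2}{2C_0}-C\|\alpha\|_\gamma^2\geq c_1\|\Op(1-\chi)\alpha\|^2-C\|\alpha\|_\gamma^2
\]
for a suitable $c_1>0$. Together with \eqref{split-energy} this shows that
\[
q(f)\geq\langle T_-\alpha,\alpha\rangle,\qquad T_-=\Re\Op(a_-)-C\gamma,
\]
for all $f$ in a subspace of $H^1(\Omega)$ of codimension at most $Cs^{n-1}$. Hence $N^N(\lambda_*)\leq n_-(T_-)+Cs^{n-1}$. Lemma \ref{key} and \eqref{weyl} give the second half of \eqref{goal}.
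\end{proof}

\section{P\'olya's bound and domain monotonicity}\label{polya}

We now restate Theorem \ref{main} for individual eigenvalues.

\begin{thm}\label{eigen}
Under \eqref{hyp} there is $C=C(n,K,v)$ such that for all $k\geq1$
\[
1-Ck^{-1/n}\leq\frac{\lambda_k^N(\Omega)}{4\pi^2}\Big(\frac{\omega_n\vol\Omega}{k}\Big)^{2/n}\leq1+Ck^{-1/n}.
\]
The multiplicity of $\lambda_k^N(\Omega)$ is at most $Ck^{1-1/n}$. Both statements also hold for the Dirichlet eigenvalues.
\end{thm}

\begin{proof}
Put $w=(2\pi)^{-n}\omega_n\lambda_k^N(\Omega)^{n/2}\vol\Omega$. The number $k$ lies between the left and right limits of $N^N$ at $\lambda_k^N(\Omega)$. By Theorem \ref{main} both limits are $w+O(1+w^{1-1/n})$. Hence $w=k+O(k^{1-1/n})$, and the jump is $O(k^{1-1/n})$. The Dirichlet case is the same.
\end{proof}

Applying this to two domains gives domain monotonicity with an asymptotically optimal factor.

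\begin{cor}\label{mono}
Let $\Omega\subseteq\Omega'$ be convex domains which both satisfy \eqref{hyp}. Then there is $C=C(n,K,v)$ such that for all $k\geq C$
\[
\lambda_k^N(\Omega')\leq\big(1+Ck^{-1/n}\big)\Big(\frac{\vol\Omega}{\vol\Omega'}\Big)^{2/n}\lambda_k^N(\Omega).
\]
\end{cor}

Volumes and eigenvalues converge under noncollapsed Gromov--Hausdorff convergence with a lower Ricci bound \cite{CC1,CC3}. The constant of Theorem \ref{main} is uniform, so we also obtain the following.

\begin{cor}\label{limit}
Let $X$ be a Gromov--Hausdorff limit of closed $n$-manifolds satisfying \eqref{hyp}. Then the counting function of the Laplacian of $X$ satisfies
\[
\Big|N(\lambda)-\frac{\omega_n\mathcal H^n(X)}{(2\pi)^n}\,\lambda^{n/2}\Big|\leq C(n,K,v)\big(1+D\sqrt\lambda\big)^{n-1}.
\]
\end{cor}

We finish by comparing these results with earlier ones. P\'olya conjectured that
\begin{equation}\label{polyaineq}
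\lambda_k^N(\Omega)\leq4\pi^2\Big(\frac{k}{\omega_n\vol\Omega}\Big)^{2/n}
\end{equation}
for Euclidean domains, and that the Dirichlet eigenvalues satisfy the opposite inequality. He proved this for periodic tilings \cite{P}. Recent progress includes the work of Filonov, Levitin, Polterovich and Sher on balls \cite{FLPS}, and the Dirichlet inequality for simply connected planar domains by Tang and Wang \cite{TW}. For general Euclidean domains Kr\"oger \cite{Kr} proved \eqref{polyaineq} with the extra factor $((n+2)/2)^{2/n}$. We do not prove the Euclidean conjecture. For closed manifolds with $\Ric\geq0$ the inequality \eqref{polyaineq} is false by Example \ref{sphere}, and Theorem \ref{eigen} determines the order of its failure.

Under a lower Ricci bound, upper estimates with the correct power $k^{2/n}$ and a larger constant were proved by Buser \cite{B1}, Li and Yau \cite{LY}, Korevaar \cite{Ko}, Colbois and Maerten \cite{CM}, and Funano \cite{F}. Those results need no lower bound for the volume, and for $\Ric\geq0$ Funano's factor is independent of $n$. Our constant is not explicit, so Theorem \ref{eigen} improves on them only when $k$ is large in terms of $n$, $K$ and $v$.

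The dependence on $v$ in Theorem \ref{eigen} is necessary. On the flat torus $\R^n/(\Z^{n-1}\times\varepsilon\Z)$, the ratio of $N(\varepsilon^{-2})$ to the Weyl term tends to $2\pi\omega_{n-1}/\omega_n>1$ as $\varepsilon\to0$. Similarly, Corollary \ref{mono} complements the volume-free estimate $\lambda_k^N(\Omega')\leq Cn^2\lambda_k^N(\Omega)$ of \cite{F} for Euclidean convex domains, studied further by Freitas and Kennedy \cite{FK}. On collapsed Ricci limit spaces even the leading term of Weyl's law can take a different form, as Dai, Honda, Pan and Wei showed \cite{DHPW}.

For rough Euclidean domains, Netrusov and Safarov \cite{NS} obtained Weyl remainders which contain a logarithm when the boundary is Lipschitz. Frank and Larson \cite{FL} proved two-term asymptotics for Riesz means of positive order, with uniform estimates on convex domains. In our argument the logarithm that would come from summing over all spectral scales is avoided by Lemmas \ref{onepatch} and \ref{glue}.

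\begin{thebibliography}{DHPW}

\bibitem[AHT]{AHT} L. Ambrosio, S. Honda and D. Tewodrose, \emph{Short-time behavior of the heat kernel and Weyl's law on $\mathrm{RCD}^*(K,N)$ spaces}, Ann. Global Anal. Geom. 53 (2018).

\bibitem[Av]{Av} V. G. Avakumovi\'c, \emph{\"Uber die Eigenfunktionen auf geschlossenen Riemannschen Mannigfaltigkeiten}, Math. Z. 65 (1956).

\bibitem[BI]{BI} M. Bronstein and V. Ivrii, \emph{Sharp spectral asymptotics for operators with irregular coefficients. I. Pushing the limits}, Comm. Partial Differential Equations 28 (2003).

\bibitem[BNS]{BNS} E. Bru\`e, A. Naber and D. Semola, \emph{Boundary regularity and stability for spaces with Ricci bounded below}, Invent. Math. 228 (2022).

\bibitem[B1]{B1} P. Buser, \emph{Beispiele f\"ur $\lambda_1$ auf kompakten Mannigfaltigkeiten}, Math. Z. 165 (1979).

\bibitem[B2]{B2} P. Buser, \emph{A note on the isoperimetric constant}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

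\bibitem[CC]{CC} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).

\bibitem[CC1]{CC1} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).

\bibitem[CC3]{CC3} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. III}, J. Differential Geom. 54 (2000).

\bibitem[CJN]{CJN} J. Cheeger, W. Jiang and A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).

\bibitem[CN]{CN} J. Cheeger and A. Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. 191 (2013).

\bibitem[CM]{CM} B. Colbois and D. Maerten, \emph{Eigenvalues estimate for the Neumann problem of a bounded domain}, J. Geom. Anal. 18 (2008).

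\bibitem[CT]{CT} J. M. Combes and L. Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. 34 (1973).

\bibitem[DHPW]{DHPW} X. Dai, S. Honda, J. Pan and G. Wei, \emph{Singular Weyl's law with Ricci curvature bounded below}, Trans. Amer. Math. Soc. Ser. B 10 (2023).

\bibitem[FLPS]{FLPS} N. Filonov, M. Levitin, I. Polterovich and D. A. Sher, \emph{P\'olya's conjecture for Euclidean balls}, Invent. Math. 234 (2023).

\bibitem[FL]{FL} R. L. Frank and S. Larson, \emph{Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains}, arXiv:2407.11808.

\bibitem[FK]{FK} P. Freitas and J. B. Kennedy, \emph{On domain monotonicity of Neumann eigenvalues of convex domains}, arXiv:2307.06593.

\bibitem[F]{F} K. Funano, \emph{A note on domain monotonicity for the Neumann eigenvalues of the Laplacian}, arXiv:2202.03598.

\bibitem[Ho]{Ho} L. H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. 121 (1968).

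\bibitem[Ko]{Ko} N. Korevaar, \emph{Upper bounds for eigenvalues of conformal metrics}, J. Differential Geom. 37 (1993).

\bibitem[Kr]{Kr} P. Kr\"oger, \emph{Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space}, J. Funct. Anal. 106 (1992).

\bibitem[Le]{Le} B. M. Levitan, \emph{On the asymptotic behavior of the spectral function of a self-adjoint differential equation of the second order}, Izv. Akad. Nauk SSSR Ser. Mat. 16 (1952).

\bibitem[LY]{LY} P. Li and S.-T. Yau, \emph{Estimates of eigenvalues of a compact Riemannian manifold}, Proc. Sympos. Pure Math. 36 (1980).

\bibitem[Mo]{Mo} E. Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. 78 (1981).

\bibitem[NS]{NS} Yu. Netrusov and Yu. Safarov, \emph{Weyl asymptotic formula for the Laplacian on domains with rough boundaries}, Comm. Math. Phys. 253 (2005).

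\bibitem[P]{P} G. P\'olya, \emph{On the eigenvalues of vibrating membranes}, Proc. London Math. Soc. 11 (1961).

\bibitem[Se]{Se} R. Seeley, \emph{An estimate near the boundary for the spectral function of the Laplace operator}, Amer. J. Math. 102 (1980).

\bibitem[TW]{TW} Q. Tang and Z. Wang, \emph{Strict Dirichlet P\'olya inequality for simply connected planar domains}, arXiv:2610.13139.

\bibitem[ZZ]{ZZ} H.-C. Zhang and X.-P. Zhu, \emph{Weyl's law on $\mathrm{RCD}^*(K,N)$ metric measure spaces}, Comm. Anal. Geom. 27 (2019).

\bibitem[Zi]{Zi} L. Zielinski, \emph{Sharp spectral asymptotics and Weyl formula for elliptic operators with non-smooth coefficients}, Math. Phys. Anal. Geom. 2 (1999).

\end{thebibliography}

\end{document}
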